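\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{asser}[theorem]{Assertion}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\cls}{c_{\rm LS}}
\newcommand{\mc}[1]{{\mathcal #1}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Glauber dynamics under the Peierls condition]{Low-temperature
Glauber dynamics under the Peierls condition on graphs with property A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider spin systems on graphs of bounded degree in which the energy
of an excitation of a reference configuration is at least proportional
to its volume. No monotonicity or symmetry is assumed. If the graph has
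Yu's property A, for instance if it is planar or hyperbolic, we prove
that the low-temperature single-site dynamics satisfies a logarithmic
Sobolev inequality uniformly in the volume. It therefore mixes in
logarithmic time from every initial state. This applies to each of the
coexisting phases of the Potts, Blume--Capel and hard-core models on
hyperbolic lattices. On every graph without property A, the uniform
inequality fails for some such system.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

A droplet of a spin system is a connected region in which the spins
differ from a reference configuration. When the energy of each droplet
is at least proportional to its volume, the low-temperature equilibrium
is a dilute gas of droplets, described by the cluster expansion
\cite{kp}. Much less is known about the dynamics, which may start from a
huge droplet and has to remove it one spin at a time.

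Let $G=(V,E)$ be a finite or countable graph, not necessarily connected,
whose degrees are at most $\Delta\ge 2$, and let $S=\{0,\dots,q-1\}$,
$q\ge 2$. Denote by $\Omega$ the set of configurations $\sigma:V\to S$
whose support $\{x:\sigma(x)\neq 0\}$ is finite, and by $|\sigma|$ the
cardinality of the support. If $\sigma$ and $\tau$ have disjoint
supports, $\sigma+\tau$ stands for their superposition. Two subsets of
$V$ are \emph{separated} if they are disjoint and no edge joins them.

The Hamiltonian is a function $\HH:\Omega\to\mathbb R$ for which there
are constants $0<\rho\le K$ such that
\begin{itemize}
\item[(H1)] $\HH(\sigma+\tau)=\HH(\sigma)+\HH(\tau)$ if the supports of
$\sigma$ and $\tau$ are separated;
\item[(H2)] $|\HH(\sigma)-\HH(\sigma')|\le K$ if $\sigma$ and $\sigma'$
differ at one site;
\item[(P)] $\HH(\sigma)\ge \rho\,|\sigma|$ for all $\sigma\in\Omega$.
\end{itemize}
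The first two conditions hold for every bounded nearest-neighbor
interaction, normalized so that the null configuration has zero energy.
As the spins can be relabeled at each site, the null configuration
represents an arbitrary reference state. Condition (P) is the Peierls
condition in its volume form. It holds for a ferromagnet in a field. On
a nonamenable graph it also holds without a field, where several phases
coexist.

For a finite set $\Lambda\subset V$, let $\Omega_\Lambda$ be the set of
configurations supported in $\Lambda$. The Gibbs measure with the
reference boundary condition is
\[
\mu_\Lambda(\sigma)=\frac{w(\sigma)}{Z_\Lambda}\;,\qquad
w(\sigma)=e^{-\beta\HH(\sigma)}\;,\qquad \sigma\in\Omega_\Lambda\;,
\]
where $Z_\Lambda$ is the partition function. A Glauber dynamics is a
continuous-time Markov chain on $\Omega_\Lambda$, reversible for
$\mu_\Lambda$, with generator
\[
(L_\Lambda f)(\sigma)=\sum_{x\in\Lambda}\sum_{s\neq\sigma(x)}
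c(\sigma,\sigma^{x,s})\,[f(\sigma^{x,s})-f(\sigma)]\;.
\]
Here $\sigma^{x,s}$ is obtained from $\sigma$ by setting the spin at $x$
equal to $s$. We assume that
\begin{equation}
\label{rates}
q^{-1}e^{-\beta K}\;\le\; c(\sigma,\sigma^{x,s})\;\le\;1\;,
\end{equation}
as is the case for the Metropolis and the heat-bath rates.

The problem is to decide whether (P) forces this dynamics to be fast at
low temperature, uniformly in $\Lambda$. Measuring speed by the
logarithmic Sobolev constant, we determine exactly the graphs on which
it does: they are the ones with property A. On these graphs the
temperature threshold is, up to an absolute factor, the usual one for
the convergence of the cluster expansion. The geometry enters only
through the size of the constant.

The proof has two parts. We first obtain a logarithmic Sobolev
inequality for a dynamics which removes whole droplets. We then cut a
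bounded piece out of a droplet. This lowers the energy and leaves
smaller droplets, so that the Dirichlet form of the droplet dynamics is
bounded by the single-site one plus a fraction of itself.

On $\mathbb Z^d$, logarithmic Sobolev inequalities have been derived
from strong spatial mixing \cite{sz,ly,mo2}, a property which involves
all boundary conditions. A weaker form of mixing suffices in dimension
two \cite{mos}. In higher dimension strong mixing may fail at
arbitrarily low temperature even if the ground state is unique
\cite{sh}. Martinelli and Olivieri \cite{mo1} obtained exponential
convergence without it for attractive systems. Recently, Yin and Khemani
\cite{yk} proved a uniform spectral gap on tori, without attractiveness,
for states joined to a product measure by a path along which
correlations decay.

On regular trees, Martinelli, Sinclair and Weitz \cite{msw1,msw2} proved
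optimal mixing for several models with suitable boundary conditions, by
a recursion which uses the absence of cycles. Bianchi \cite{bi} obtained
a uniform spectral gap for the low-temperature Ising model with plus
boundary condition on a class of graphs which contains the hyperbolic
lattices of large degree. This bounds the mixing time linearly in the
volume. For general systems satisfying (P) on these graphs, we know of
no earlier bound better than the exponential of the cutwidth \cite{bkmp}.
That bound is polynomial for hyperbolic balls, and $e^{O(\sqrt n)}$ for
planar graphs with $n$ vertices. We replace both by $O(\log n)$.

Chains which add and remove whole droplets were studied by Fern\'andez,
Ferrari and Garcia \cite{ffg}, by Dai Pra and Posta \cite{dp}, and by
Chen, Galanis, Goldberg, Perkins, Stewart and Vigoda \cite{cg}. The last
paper also bounds polynomially the mixing time of a single-site dynamics
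\emph{restricted} to configurations with small droplets. No restriction
is imposed here. The idea of lowering the energy by flipping bounded
sets with small boundary is due, for the Ising model, to Young \cite{yo}
and to Montanari and Saberi \cite{ms}. The latter authors identified the
energy barrier as $\beta\to\infty$ on a fixed graph. Our converse is in
the spirit of the characterization of amenability by Jonasson and Steif
\cite{js}. Finally, (P) fails for the zero-field Ising model on
$\mathbb Z^d$, and our results say nothing about that case, for which we
refer to Ganguly and Gheissari \cite{gg}.

\section{Notation and Results}
\label{sec1}

The Dirichlet form of the dynamics is $\mc D_\Lambda(f)=-\mu_\Lambda(f
L_\Lambda f)$. For a probability measure $p$ and $F\ge0$, set
$\Ent_p(F)=p(F\log F)-p(F)\log p(F)$, and write $\Ent_\Lambda$ when
$p=\mu_\Lambda$. Let $\cls(\Lambda)$ be the smallest constant such that
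\[
\Ent_\Lambda(f^2)\;\le\;\cls(\Lambda)\,\mc D_\Lambda(f)
\quad\text{for all } f:\Omega_\Lambda\to\mathbb R\;.
\]
Denote by $t_{\rm mix}(\Lambda,\delta)$ the first time at which, for
every initial state, the law of the chain is within $\delta$ of
$\mu_\Lambda$ in total variation. Low temperature means that
\begin{equation}
\label{low}
\beta\rho\;\ge\;8\log(e\Delta q)\;.
\end{equation}

\smallskip\noindent{\bf Property A.}
For disjoint sets $A$, $B$, let $\cut(A,B)$ be the number of edges
between them. A finite set $A$ has \emph{cutwidth} at most $W$ if it can
be ordered so that $\cut(A_t,A\setminus A_t)\le W$ for each initial
segment $A_t$.

Fix $0<\epsilon\le1$. Denote by $W(G,\epsilon)$ the smallest integer
$W\ge1$ with the following property: every finite set $U\subset V$ can be
partitioned into sets of cardinality at most $W/\epsilon$ and cutwidth
at most $W$, in such a way that at most $\epsilon|U|$ edges join distinct
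sets. If there is no such integer, $W(G,\epsilon)=\infty$. We say that
$G$ has \emph{property A} if $W(G,\epsilon)<\infty$ for all $\epsilon$.

The cutwidth of $A$ is at most $\Delta|A|$. Thus property A only asks for
parts of bounded size, a condition also called local hyperfiniteness.
Elek \cite{el} proved that for graphs of bounded degree it is equivalent
to the property introduced by Yu \cite{yu}. It holds for planar graphs
and graphs with an excluded minor (Lemma \ref{sep}). It also holds for
Cayley graphs of amenable, hyperbolic and linear groups, and in general
a Cayley graph has it if and only if the group is exact; see
\cite{ny,ghw}.

\begin{theorem}
\label{mt1}
Assume {\rm (H1), (H2), (P)} and \eqref{low}, and let
$W=W(G,\rho/(16K))$. Then, for every finite nonempty $\Lambda\subset V$
and $0<\delta<1$,
\[
\cls(\Lambda)\;\le\; e^{20\beta KW}\;,\qquad
t_{\rm mix}(\Lambda,\delta)\;\le\;\frac14\,e^{20\beta KW}\,
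\log\frac{\beta K|\Lambda|}{\delta^2}\;\cdot
\]
In particular, $\sup_\Lambda\cls(\Lambda)<\infty$ if $G$ has property A.
\end{theorem}

A time of order $\log|\Lambda|$ corresponds to $|\Lambda|\log|\Lambda|$
updates, which is the optimal order \cite{hs}. Interactions of any finite
range are covered by Lemma \ref{pow}. For such interactions and the
Metropolis or heat-bath rates, the inequality passes to every
infinite-volume limit of the measures $\mu_\Lambda$, since for a local
function $f$ both sides are built from expectations of local functions.

The hypothesis on the graph cannot be weakened.

\begin{theorem}
\label{mt2}
Assume that $G$ does not have property A, and let $q=2$. There are
$0<h<1$ and couplings $J_{xy}\in\{0,1\}$ such that the Hamiltonian
\begin{equation}
\label{ising}
\HH(\sigma)=\sum_{xy\in E}J_{xy}\,{\bf 1}\{\sigma(x)\ne\sigma(y)\}
\;+\;h\,|\sigma|\;,
\end{equation}
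which satisfies {\rm (H1), (H2), (P)} with $\rho=h$ and $K=\Delta+1$, has
$\sup_\Lambda\cls(\Lambda)=\infty$ for every $\beta$ satisfying
\eqref{low}.
\end{theorem}

This converse concerns the logarithmic Sobolev constant. We make no
claim about the mixing time on a general graph without property A.

\smallskip\noindent{\bf The nucleation barrier.}
The exponent in Theorem \ref{mt1} has a simple meaning. Erasing a subset
of a droplet gains $\rho$ per site and costs at most a multiple of $K$
per edge which is cut. The operation is profitable when the ratio of
boundary to volume is below a multiple of $\rho/K$, and $KW$ bounds the
order of the energy which has to be borrowed on the way. On
$\mathbb Z^d$, a partition into cubes gives $W\le C(d)(K/\rho)^{d-1}$.
The next result states that no planar graph is worse than the square
lattice.

\begin{corollary}
\label{planar}
Assume that $G$ is planar, or excludes a fixed minor. Under the
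hypotheses of Theorem \ref{mt1}, $\cls(\Lambda)\le\exp\{C_0\,\beta
K^2/\rho\}$, where $C_0$ depends only on $\Delta$ and on the minor. The
order of the exponent is attained by the Ising model on square boxes.
\end{corollary}

\smallskip\noindent{\bf Coexisting phases.}
Let $J$ be a symmetric function on $S\times S$ which vanishes on the
diagonal and is at least $1$ elsewhere, and let $\varphi:S\to\mathbb R$.
Consider
\begin{equation}
\label{ferro}
\HH(\sigma)=\sum_{xy\in E}J(\sigma(x),\sigma(y))
+\sum_{x\in V}[\varphi(\sigma(x))-\varphi(0)]\;.
\end{equation}
This includes the Potts and the Blume--Capel models, with arbitrary
fields and chemical potential. Denote by $\iota(G)$ the infimum of
$\cut(A,V\setminus A)/|A|$ over the finite nonempty sets $A$.

\begin{corollary}
\label{potts}
Assume that $G$ has property A and that
\[
\rho\;:=\;\iota(G)+\min_{s\ne0}\,[\varphi(s)-\varphi(0)]\;>\;0\;.
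\]
Under \eqref{low}, the Hamiltonian \eqref{ferro} satisfies
$\sup_\Lambda\cls(\Lambda)<\infty$ and $t_{\rm
mix}(\Lambda,1/4)=O(\log|\Lambda|)$.
\end{corollary}

Every regular hyperbolic lattice is planar and has $\iota(G)>0$
\cite{hjl}. If the oscillation of $\varphi$ is less than $\iota(G)$, any
spin value may play the role of $0$. The $q$ resulting phases are
distinct, because $\mu_\Lambda(\sigma(x)\neq0)\le 1/3$ by \eqref{sum}
below. Thus even weak spatial mixing fails, and yet each phase is reached
in logarithmic time from every initial state. At the other extreme, if
$0$ is the only minimizer of $\varphi$, the corollary applies to finite
planar graphs with free boundary, with constants which are uniform by
Corollary \ref{planar}.

Hard constraints can be treated as well. Let $G$ be bipartite, with even
and odd vertices, and denote by $N(A)$ the set of neighbors of $A$.
Assume that, for some $\alpha>0$,
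\begin{equation}
\label{hall}
|N(A)|\;\ge\;(1+\alpha)\,|A|\quad\text{for all finite sets $A$ of odd
vertices.}
\end{equation}
This holds with $\alpha=1/k$ if the even degrees are at most $k$ and the
odd ones at least $k+1$. It holds with $\alpha=\iota(G)/k$ if $G$ is
$k$-regular and nonamenable, since $k(|N(A)|-|A|)$ edges leave $A\cup
N(A)$.

\begin{corollary}
\label{hard}
Assume that $G$ has property A, that \eqref{hall} holds, and that
$\lambda\ge(2e\Delta^2)^{8/\alpha}$. Let $\Lambda$ be a finite set which
contains the neighbors of its odd vertices. The heat-bath dynamics of the
hard-core model with fugacity $\lambda$ on $\Lambda$ has a logarithmic
Sobolev constant bounded uniformly in $\Lambda$, and mixing time
$O(\log|\Lambda|)$.
\end{corollary}

Section \ref{sec2} collects general facts on entropy and on graphs. The
droplet dynamics is examined in Section \ref{gas}, and it is compared
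with the single-site one in Section \ref{erosion}. Theorem \ref{mt1} and
its corollaries follow in Section \ref{proof1}. The lower bounds are
obtained in Section \ref{proof2}.

\section{Entropy, droplets and partitions}
\label{sec2}

\noindent{\bf Entropy.}
We use two known facts. The first is Rothaus' lemma
\cite[Lemma 5.1.4]{bgl}: for every function $g$ and constant $a$,
$\Ent_p((g+a)^2)\le\Ent_p(g^2)+2p(g^2)$. The second \cite{ds} is that,
for a reversible chain with stationary measure $\mu$ and logarithmic
Sobolev constant $c$, the law $\nu_t$ at time $t$ satisfies
\begin{equation}
\label{mix}
2\,\Vert\nu_t-\mu\Vert_{\rm TV}^2\;\le\;e^{-4t/c}\,
\log\frac1{\min\mu}\;\cdot
\end{equation}

\begin{lemma}
\label{ent}
Let $p$ be a positive probability measure on a finite set, and $o$ a
point of this set. For every function $n$,
\[
\Ent_p(n^2)\;\le\;\sum_{i\ne o}p_i\,\Big(2+\log\frac1{p_i}\Big)
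(n_i-n_o)^2\;.
\]
\end{lemma}

\begin{proof}
Apply Rothaus' lemma to $g=n-n_o$. As $p_ig_i^2\le p(g^2)$, we have that
$\Ent_p(g^2)\le\sum_ip_ig_i^2\log(1/p_i)$.
\end{proof}

\smallskip\noindent{\bf Droplets.}
A \emph{droplet} is a configuration $\gamma$ whose support is nonempty
and connected. We write $x\in\gamma$ if $x$ belongs to the support. The
union of the support and of its neighbors is denoted by $\bar\gamma$, so
that $|\bar\gamma|\le(\Delta+1)|\gamma|$. For $A\subset V$, let
$\sigma_A$ be equal to $\sigma$ on $A$ and to $0$ elsewhere, and let
$\sigma-\sigma_A$ be equal to $0$ on $A$ and to $\sigma$ elsewhere. The
restrictions of $\sigma$ to the connected components of its support are
the droplets of $\sigma$. They form a set $\Gamma(\sigma)$, and by (H1),
$w(\sigma)=\prod_{\gamma\in\Gamma(\sigma)}w(\gamma)$.

A vertex belongs to at most $(e\Delta)^n$ connected sets of cardinality
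$n$ \cite[Lemma 2.1]{bckl}. It therefore belongs to at most $z^n$
droplets of size $n$, where $z=e\Delta q$. Since $n^3\le3^n$ and $3e\le
z$, condition \eqref{low} yields that, for all $x$,
\begin{equation}
\label{sum}
\sum_{\gamma\ni x}|\gamma|^3\,e^{|\gamma|}\,e^{-\beta\rho|\gamma|/2}
\;\le\;\sum_{n\ge1}z^{-2n}\;\le\;\frac1{4(\Delta+1)^2}\;\cdot
\end{equation}
By (P), the same bound holds with $w(\gamma)$ in place of
$e^{-\beta\rho|\gamma|/2}$. Note also that \eqref{low} implies
$\beta K\ge\beta\rho>19$.

\smallskip\noindent{\bf Partitions.}
The next two lemmata are standard. Short proofs are included for
completeness.

\begin{lemma}
\label{sep}
Assume that every finite set $U$ with at least two vertices can be split
into two sets of cardinality at most $3|U|/4$, joined by at most
$b\sqrt{|U|}$ edges. Then $W(G,\epsilon)\le\lceil64b^2/\epsilon\rceil$.
\end{lemma}

\begin{proof}
Split $U$ recursively until all parts have at most $R=(8b/\epsilon)^2$
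vertices. When a set $U'$ is split, charge $b/\sqrt{|U'|}$ to each of its
vertices. As $\sum_{j\ge0}(3/4)^{j/2}<8$, each vertex receives at most
$8b/\sqrt R=\epsilon$. To order a part $A$, continue the splitting and
always list one half before the other. The cutwidth is then at most
$8b\sqrt{|A|}\le64b^2/\epsilon$.
\end{proof}

\begin{lemma}
\label{pow}
If $G$ has property A, so does the graph $G^{(r)}$ in which two vertices
are adjacent when their distance in $G$ is at most $r$.
\end{lemma}

\begin{proof}
The $r$-neighborhood $U'$ of $U$ has at most $\Delta^{r+1}|U|$ vertices.
Partition $U'$ into bounded sets joined by at most $\epsilon|U'|$ edges,
and restrict the partition to $U$. An edge of $G^{(r)}$ between distinct
parts corresponds to a path in $U'$, of length at most $r$, which uses
one of these edges. Each of them serves at most $\Delta^{2r+2}$ pairs.
Hence at most $\Delta^{3r+3}\epsilon|U|$ edges of $G^{(r)}$ join distinct
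parts.
\end{proof}

\section{The gas of droplets}
\label{gas}

Throughout this section and the next, (H1), (H2), (P) and \eqref{low} are
in force. For a droplet $\gamma$ and a function $f$, let
\[
a_\Lambda(f;\gamma)=\sum_{\sigma\in\Omega_\Lambda:\,\gamma\in\Gamma(\sigma)}
\mu_\Lambda(\sigma)\,[f(\sigma)-f(\sigma-\gamma)]^2\;,\qquad
\mc P_\Lambda(f)=\sum_\gamma|\gamma|\,a_\Lambda(f;\gamma)\;.
\]
Thus $\mc P_\Lambda$ is the Dirichlet form of a chain in which a droplet
disappears at a rate equal to its size. The following result does not
require property A.

\begin{proposition}
\label{p1}
For every finite $\Lambda$ and every $f$, $\Ent_\Lambda(f^2)\le8\beta
K\,\mc P_\Lambda(f)$.
\end{proposition}

We follow the martingale scheme of Lu and Yau \cite{ly}, but reveal one
droplet at a time rather than one spin. In this way only the reference
boundary condition ever appears. Two assertions prepare the argument.

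Fix $x\in\Lambda$. Let $\xi$ be the droplet of $\sigma$ which contains
$x$, with $\xi=o$ if $\sigma(x)=0$, and let $p$ be the law of $\xi$ under
$\mu_\Lambda$. Set
\[
\Lambda_o=\Lambda\setminus\{x\}\;,\quad f_o=f\;,\qquad
\Lambda_\gamma=\Lambda\setminus\bar\gamma\;,\quad
f_\gamma=f(\,\cdot+\gamma)\;,
\]
where $\gamma$ runs over the droplets in $\Omega_\Lambda$ which contain
$x$. By (H1), given $\xi$, the rest of the configuration has law
$\mu_{\Lambda_\xi}$, and $p_\gamma=w(\gamma)Z_{\Lambda_\gamma}/Z_\Lambda$.

\begin{asser}
\label{a1}
We have that $Z_\Lambda\le e^{1/(\Delta+1)}Z_{\Lambda\setminus\{x\}}$.
Consequently,
\[
e^{-(\beta K+1)|\gamma|}\;\le\;p_\gamma\;\le\;w(\gamma)\;.
\]
Moreover, if $\Lambda_\gamma\subset\Lambda'\subset\Lambda$, then
$a_{\Lambda'}(f;\gamma')\le e^{|\gamma|}a_\Lambda(f;\gamma')$ for every
droplet $\gamma'$.
\end{asser}

\begin{proof}
The partition function increases with the volume. Hence
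\[
Z_\Lambda=Z_{\Lambda_o}+\sum_{\gamma\ni x}w(\gamma)Z_{\Lambda_\gamma}
\;\le\;Z_{\Lambda_o}\Big(1+\sum_{\gamma\ni x}w(\gamma)\Big)\;,
\]
and the first claim follows from \eqref{sum}. Iterating it gives
$Z_\Lambda\le e^{|\gamma|}Z_{\Lambda'}$. The bounds on $p_\gamma$ follow
because $\HH(\gamma)\le K|\gamma|$. The last claim follows because
$Z_\Lambda\,a_\Lambda(f;\gamma')$ increases with $\Lambda$.
\end{proof}

Define two nonnegative matrices indexed by $V$, which do not depend on
$\Lambda$:
\[
M(x,y)=2\sum_{\gamma:\,x\in\gamma,\;y\in\bar\gamma}
|\gamma|\,|\bar\gamma|\,e^{|\gamma|}\,w(\gamma)\;,\qquad
Q=2\sum_{k\ge0}M^k\;.
\]
If $y\in\bar\gamma$, then $\gamma$ contains $y$ or one of its neighbors.
By \eqref{sum}, the column sums of $M$ are therefore at most $1/2$, and
those of $Q$ at most $4$. Thus
\begin{equation}
\label{col}
Q=2I+MQ\;,\qquad \sum_{x\in V}(MQ)(x,y)\;\le\;2\quad\text{for all }y\;.
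\end{equation}

Write $\Vert f\Vert_\Lambda=\mu_\Lambda(f^2)^{1/2}$ and
$b_\Lambda(y)=\sum_{\gamma\ni y}a_\Lambda(f;\gamma)$, and set
\[
n_\xi=\Vert f_\xi\Vert_{\Lambda_\xi}\;,\qquad
T_\gamma=p_\gamma\,(n_\gamma-n_o)^2\;.
\]

\begin{asser}
\label{a2}
For every finite $\Lambda$ and $x\in\Lambda$,
\begin{gather}
\label{inf1}
\big(\Vert f\Vert_\Lambda-\Vert f\Vert_{\Lambda\setminus\{x\}}\big)^2
\;\le\;(Qb_\Lambda)(x)\;,\\
\label{inf2}
\sum_{\gamma\ni x}|\gamma|\,T_\gamma\;\le\;
2\sum_{\gamma\ni x}|\gamma|\,a_\Lambda(f;\gamma)+(MQb_\Lambda)(x)\;.
\end{gather}
\end{asser}

\begin{proof}
We argue by induction on $|\Lambda|$, assuming \eqref{inf1} for all
proper subsets of $\Lambda$. Write
\[
n_\gamma-n_o=\big(\Vert f_\gamma\Vert_{\Lambda_\gamma}
-\Vert f\Vert_{\Lambda_\gamma}\big)
+\big(\Vert f\Vert_{\Lambda_\gamma}-\Vert f\Vert_{\Lambda_o}\big)\;.
\]
By the triangle inequality, $p_\gamma$ times the square of the first
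difference is at most $p_\gamma\Vert
f_\gamma-f\Vert^2_{\Lambda_\gamma}=a_\Lambda(f;\gamma)$.

To estimate the second difference, pass from $\Lambda_o$ to
$\Lambda_\gamma$ by deleting one site of $\bar\gamma$ at a time, and
apply \eqref{inf1} at each step. By Assertion \ref{a1}, $b_{\Lambda'}\le
e^{|\gamma|}b_\Lambda$ for each intermediate set $\Lambda'$. By the
Schwarz inequality, and since $p_\gamma\le w(\gamma)$,
\begin{equation}
\label{T}
T_\gamma\;\le\;2\,a_\Lambda(f;\gamma)+
2\,w(\gamma)\,|\bar\gamma|\,e^{|\gamma|}
\sum_{y\in\bar\gamma}(Qb_\Lambda)(y)\;.
\end{equation}
Multiplying by $|\gamma|$ and summing over $\gamma\ni x$ gives
\eqref{inf2}.

On the other hand, $\Vert f\Vert_\Lambda$ is the norm of $n$ in
$L^2(p)$. By the triangle inequality in this space, the left-hand side of
\eqref{inf1} is at most $\sum_{\gamma\ni x}T_\gamma$. By \eqref{T} and
\eqref{col}, this sum is bounded by
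$2b_\Lambda(x)+(MQb_\Lambda)(x)=(Qb_\Lambda)(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
For a droplet $\gamma'$, let $m(x,\gamma')=\sum_{y\in\gamma'}(MQ)(x,y)$.
We show by induction on $|\Lambda|$ that, for all $f$,
\begin{equation}
\label{ind}
\Ent_\Lambda(f^2)\;\le\;2\beta K\sum_{\gamma'}\Big\{2|\gamma'|+
\sum_{u\in\Lambda}m(u,\gamma')\Big\}\,a_\Lambda(f;\gamma')\;.
\end{equation}
This is enough, since by \eqref{col} the expression in braces is at most
$4|\gamma'|$.

The empty set is trivial. Otherwise, fix $x\in\Lambda$ and condition on
$\xi$:
\begin{equation}
\label{chain}
\Ent_\Lambda(f^2)=\Ent_p(n^2)+\sum_\xi p_\xi\,\Ent_{\Lambda_\xi}(f_\xi^2)\;.
\end{equation}
By Assertion \ref{a1}, $2+\log(1/p_\gamma)\le(\beta K+3)|\gamma|\le2\beta
K|\gamma|$. Hence, by Lemma \ref{ent} and \eqref{inf2},
\[
\Ent_p(n^2)\;\le\;2\beta K\sum_{\gamma'}\big\{2|\gamma'|\,
{\bf 1}\{x\in\gamma'\}+m(x,\gamma')\big\}\,a_\Lambda(f;\gamma')\;.
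\]
The droplets of $\sigma$ which avoid $x$ are those of the configuration
in $\Lambda_\xi$. Therefore,
\[
\sum_\xi p_\xi\,a_{\Lambda_\xi}(f_\xi;\gamma')=
{\bf 1}\{x\notin\gamma'\}\,a_\Lambda(f;\gamma')\;.
\]
As $\Lambda_\xi\subset\Lambda\setminus\{x\}$, the induction hypothesis
bounds the sum in \eqref{chain} by
\[
2\beta K\sum_{\gamma':\,x\notin\gamma'}\Big\{2|\gamma'|+
\sum_{u\in\Lambda\setminus\{x\}}m(u,\gamma')\Big\}\,a_\Lambda(f;\gamma')\;.
\]
Adding the two estimates gives \eqref{ind}.
\end{proof}

\section{The erosion of a droplet}
\label{erosion}

Let $\epsilon=\rho/(16K)$, and assume that $W=W(G,\epsilon)$ is finite.
Fix $\Lambda$ and $f$, write $\mu$ for $\mu_\Lambda$, and set
\[
\mc D^0_\Lambda(f)=\sum_{\sigma\in\Omega_\Lambda}\;\sum_{x:\,\sigma(x)\ne0}
\mu(\sigma)\,[f(\sigma)-f(\sigma^{x,0})]^2\;.
\]

\begin{proposition}
\label{p2}
We have that $\mc P_\Lambda(f)\le2\,e^{16\beta KW}\,\mc D^0_\Lambda(f)$.
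\end{proposition}

A direct comparison, with one path for each droplet, would have a
congestion which grows with the size of the droplet. We follow instead
only the beginning of the path, and regard what remains of the droplet as
new terms of $\mc P_\Lambda$. We start with the energy released by a
partial erasure.

\begin{asser}
\label{a3}
Let $C$ be the support of a droplet of $\sigma$. For every $B\subset C$,
\[
\HH(\sigma)-\HH(\sigma-\sigma_B)\;\ge\;\rho\,|B|-2K\cut(B,C\setminus B)\;.
\]
\end{asser}

\begin{proof}
Let $B^\circ$ be the set of sites of $B$ with no neighbor in $C\setminus
B$. Then $k:=|B\setminus B^\circ|\le\cut(B,C\setminus B)$. By (H2),
erasing $B\setminus B^\circ$ changes the energy by at most $Kk$. The
result is the superposition of $\sigma-\sigma_B$ and $\sigma_{B^\circ}$,
whose supports are separated. By (H1) and (P),
\[
\HH(\sigma)\;\ge\;\HH(\sigma-\sigma_B)+\rho\,(|B|-k)-Kk\;.
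\]
It remains to recall that $\rho\le K$.
\end{proof}

For each droplet $\gamma$, with support $C$, fix a partition of $C$ as in
the definition of $W(G,\epsilon)$. Replacing the parts by their connected
components, we may assume that they are connected. For each set $A$ which
occurs as a part, fix an ordering of cutwidth at most $W$.

A part $A$ is \emph{good} for $\gamma$ if $\cut(A,C\setminus
A)\le4\epsilon|A|$. The sum of $\cut(A,C\setminus A)$ over all parts is
at most $2\epsilon|C|$. The parts which are not good therefore cover at
most half of $C$, so that
\begin{equation}
\label{half}
|\gamma|\;\le\;2\sum_{A\text{ good for }\gamma}|A|\;.
\end{equation}

Let $A$ be good for $\gamma$, and let $\gamma_1,\dots,\gamma_k$ be the
droplets of $\gamma-\gamma_A$, listed in an order which depends only on
$\gamma$ and $A$. Since $C$ is connected, each $\gamma_j$ is adjacent to
$A$. In particular, $k\le4\epsilon|A|$ and $k+1\le2|A|$. For $\sigma$
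such that $\gamma\in\Gamma(\sigma)$, define
\[
\sigma_0=\sigma-\sigma_A\;,\qquad\sigma_j=\sigma_{j-1}-\gamma_j\;,
\quad1\le j\le k\;.
\]
Then $\gamma_j\in\Gamma(\sigma_{j-1})$ and $\sigma_k=\sigma-\gamma$. By
Assertion \ref{a3} and the choice of $\epsilon$, and by (H1) and (P),
\begin{equation}
\label{drop}
\HH(\sigma)-\HH(\sigma_0)\;\ge\;\frac\rho2\,|A|\;,\qquad
\HH(\sigma_{j-1})-\HH(\sigma_j)\;\ge\;\rho\,|\gamma_j|\;.
\end{equation}

By \eqref{half} and the Schwarz inequality,
\begin{equation}
\label{split}
\mc P_\Lambda(f)\;\le\;\Sigma_1+\Sigma_2\;,
\end{equation}
where
\begin{align*}
\Sigma_1&=\sum_{\sigma,\gamma,A}4|A|^2\,\mu(\sigma)\,
[f(\sigma)-f(\sigma_0)]^2\;,\\
\Sigma_2&=\sum_{\sigma,\gamma,A}\;\sum_{j=1}^k4|A|^2\,\mu(\sigma)\,
[f(\sigma_{j-1})-f(\sigma_j)]^2\;.
\end{align*}
In both sums $\sigma\in\Omega_\Lambda$, $\gamma\in\Gamma(\sigma)$, and
$A$ is good for $\gamma$.

\begin{asser}
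\label{a4}
We have that $\Sigma_1\le e^{16\beta KW}\mc D^0_\Lambda(f)$.
\end{asser}

\begin{proof}
Erase the sites $x_1,\dots,x_{|A|}$ of $A$ in the prescribed order. Let
$A_t=\{x_1,\dots,x_t\}$ and $\eta_t=\sigma-\sigma_{A_t}$. As $A$ is good
and $|A|\le R:=W/\epsilon$,
\[
\cut(A_t,C\setminus A_t)\;\le\;W+4\epsilon|A|\;\le\;5W\;.
\]
By Assertion \ref{a3}, $\mu(\sigma)\le e^{10\beta KW}\mu(\eta_t)$ for all
$t$. Hence,
\[
\Sigma_1\;\le\;e^{10\beta KW}\sum_{\sigma,\gamma,A}4|A|^3
\sum_{t=1}^{|A|}\mu(\eta_{t-1})\,[f(\eta_{t-1})-f(\eta_t)]^2\;.
\]
Fix the pair $(\eta_{t-1},x_t)$. The indices $\sigma$, $\gamma$, $A$, $t$
are then determined by $\sigma_A$, which is a droplet of size at most $R$
containing $x_t$. The total coefficient of the corresponding term of $\mc
D^0_\Lambda(f)$ in the last sum is thus at most
\[
\sum_{1\le n\le R}4n^3z^n\;\le\;8\,(3z)^R\;\le\;z^{3R}\;\le\;
e^{3\beta\rho R/8}\;=\;e^{6\beta KW}\;,
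\]
where we used \eqref{low} and $\rho/\epsilon=16K$.
\end{proof}

The estimate of $\Sigma_2$ involves neither $W$ nor $K$. This is why the
threshold \eqref{low} does not depend on them.

\begin{asser}
\label{a5}
We have that $\Sigma_2\le\frac12\,\mc P_\Lambda(f)$.
\end{asser}

\begin{proof}
To the indices $(\sigma,\gamma,A,j)$ associate
\[
\eta=\sigma_{j-1}\;,\qquad\gamma'=\gamma_j\;,\qquad
\tau=\sigma_A+\gamma_1+\dots+\gamma_{j-1}\;.
\]
The set $A$ is connected and is adjacent to each $\gamma_i$. Thus $\tau$
is a droplet which contains a neighbor of the support of $\gamma'$.
Moreover, $|A|\le|\tau|$ and, by \eqref{drop},
\[
\mu(\sigma)\;\le\;e^{-\beta\rho|\tau|/2}\,\mu(\eta)\;.
\]

At most $|\tau|$ choices of the indices lead to a given triple
$(\eta,\gamma',\tau)$. Indeed, $\sigma=\eta+\tau$, and $\gamma$ is the
droplet of $\sigma$ which contains the support of $\gamma'$. The set $A$
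is one of the parts of $\gamma$ contained in the support of $\tau$. Once
it is chosen, $j$ is determined by $\gamma_j=\gamma'$.

The support of $\gamma'$ has at most $\Delta|\gamma'|$ neighbors. By
\eqref{sum}, the coefficient of $\mu(\eta)[f(\eta)-f(\eta-\gamma')]^2$ in
$\Sigma_2$ is therefore at most
\[
\Delta\,|\gamma'|\,\sup_{x\in V}\sum_{\tau\ni x}4\,|\tau|^3\,
e^{-\beta\rho|\tau|/2}\;\le\;\frac{\Delta\,|\gamma'|}{(\Delta+1)^2}
\;\le\;\frac{|\gamma'|}2\;\cdot
\]
Summing over $\eta\in\Omega_\Lambda$ and $\gamma'\in\Gamma(\eta)$ yields
the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Insert Assertions \ref{a4} and \ref{a5} in \eqref{split}, and move the
finite quantity $\frac12\mc P_\Lambda(f)$ to the left-hand side.
\end{proof}

\section{Proof of Theorem \ref{mt1} and of its corollaries}
\label{proof1}

\begin{proof}[Proof of Theorem \ref{mt1}]
We may assume that $W<\infty$. By reversibility and \eqref{rates}, $\mc
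D^0_\Lambda\le q\,e^{\beta K}\mc D_\Lambda$. Propositions \ref{p1} and
\ref{p2} then give
\[
\cls(\Lambda)\;\le\;16\,\beta K\,q\,e^{\beta K}\,e^{16\beta KW}\;.
\]
By \eqref{low}, both $16\beta K$ and $q$ are at most $e^{\beta K}$. This
proves the first bound. By (H2) and Assertion \ref{a1},
$\log(1/\mu_\Lambda(\sigma))\le\beta K|\Lambda|+|\Lambda|\le2\beta
K|\Lambda|$, and the second bound follows from \eqref{mix}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{planar}]
By the separator theorems of \cite{lt,ast}, an $n$-vertex graph in the
class has a set of $O(\sqrt n)$ vertices whose removal leaves two
separated sets with at most $2n/3$ vertices each. Adding the removed
vertices to the smaller set verifies the hypothesis of Lemma \ref{sep}
for large $n$. For bounded $n$ any balanced splitting will do. Hence
$W\le C_0K/\rho$, and Theorem \ref{mt1} applies. The matching lower bound
is proved at the end of Section \ref{proof2}.
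\end{proof}

\begin{proof}[Proof of Corollary \ref{potts}]
Conditions (H1) and (H2) are clear, with $K=\Delta\max
J+\max\varphi-\min\varphi$. At least $\iota(G)|\sigma|$ edges leave the
support of $\sigma$, and each costs at least $1$. This gives (P).
\end{proof}

\begin{proof}[Proof of Corollary \ref{hard}]
In this proof, $C_0$ denotes constants which do not depend on $\Lambda$.
Let $\nu$ be the hard-core measure. Write an independent set as $(A,B)$,
where $A$ is its odd part and $B$ its even part. The Dirichlet form is
\[
\mc D(f)=\frac1{1+\lambda}\sum_I\sum_{x\in I}\nu(I)\,
[f(I)-f(I\setminus\{x\})]^2\;.
\]
Given $A$, each even site of $\Lambda\setminus N(A)$ is occupied
independently with probability $\lambda/(1+\lambda)$. The law $\mu$ of
$A$ is thus the Gibbs measure, with $\beta=1$ and $q=2$, of
\[
\HH(A)=|N(A)|\log(1+\lambda)-|A|\log\lambda\;.
\]
Consider the graph induced by $G^{(2)}$ on the odd vertices. Its degrees
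are at most $\Delta^2$, and it has property A by Lemma \ref{pow}. On this
graph, $\HH$ satisfies (H1), (H2) with $K=\Delta\log(1+\lambda)$, and, by
\eqref{hall}, (P) with $\rho=\alpha\log\lambda$. The assumption on
$\lambda$ is \eqref{low}.

Let $F(A)=\nu(f^2\,|\,A)^{1/2}$. Then
\[
\Ent_\nu(f^2)=\nu\big[\Ent(f^2\,|\,A)\big]+\Ent_\mu(F^2)\;.
\]
The first term is at most $C_0\mc D(f)$, by the tensorization of the
two-point logarithmic Sobolev inequality \cite{ds}. By Theorem \ref{mt1},
the second is at most
\begin{equation}
\label{hc}
C_0\sum_A\sum_{x\in A}\mu(A)\,[F(A)-F(A\setminus\{x\})]^2\;.
\end{equation}

Let $B$ have law $\nu(\cdot\,|\,A)$. Independently, let $B'$ contain each
site of $N(A)\setminus N(A\setminus\{x\})$ with probability
$\lambda/(1+\lambda)$. Then $B\cup B'$ has law
$\nu(\cdot\,|\,A\setminus\{x\})$. By the triangle inequality, the square
in \eqref{hc} is at most the expectation of
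$[f(A,B)-f(A\setminus\{x\},B\cup B')]^2$.

Join these two independent sets by removing $x$ and then adding the sites
of $B'$ one by one. The path has at most $\Delta+1$ steps, and each of
its states has probability at least $\nu(A,B)/\lambda$. A given step, at
a site $y$, arises from a bounded number of choices of $(x,A,B,B')$,
because $x$ is equal or adjacent to $y$ and only $x$ and its neighbors
are modified. Hence \eqref{hc} is at most $C_0\mc D(f)$. The bound on the
mixing time follows from \eqref{mix}, as
$\min\nu\ge(2\lambda)^{-|\Lambda|}$.
\end{proof}

\section{Proof of Theorem \ref{mt2}}
\label{proof2}

Fix $h>0$ and an integer $R\ge1$. A finite nonempty set $U$ is an
\emph{$(h,R)$-trap} if
\[
\cut(A,U\setminus A)\;\ge\;2h\,|A|\quad\text{for all }A\subset U
\text{ such that }|A|\le R\;.
\]
A droplet which fills a trap can only be destroyed by nucleating a hole
with more than $R$ sites.

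\begin{lemma}
\label{l1}
Let $U$ be an $(h,R)$-trap. Consider the Hamiltonian \eqref{ising}, with
$J_{xy}=1$ on the edges inside $U$ and $J_{xy}=0$ on the edges which
leave $U$. If $\beta h\ge8\log(2e\Delta)$, then
\[
\cls(U)\;\ge\;\frac{1}{e\Delta}\,e^{\beta hR/2}\;.
\]
\end{lemma}

\begin{proof}
Describe $\sigma\in\Omega_U$ by the set $T$ of its zeros in $U$. Let $\mc
M$ be the event that all components of $T$ have at most $R$ sites. The
energy is
\[
\HH(\sigma)=h|U|+\sum_A\big\{\cut(A,U\setminus A)-h|A|\big\}\;,
\]
where the sum runs over the components of $T$. On $\mc M$, each term is
at least $h|A|$. As $Z_U\ge1$,
\[
\mu_U(\mc M)\;\le\;e^{-\beta h|U|}\,(1+e^{-\beta h})^{|U|}\;\le\;e^{-|U|}\;.
\]
For $f={\bf 1}_{\mc M}$, this gives $\Ent_U(f^2)\ge|U|\,\mu_U(\mc M)$.

A flip at $x$ leaves $\mc M$ only if $x\notin T$ and the component $B$ of
$x$ in $T\cup\{x\}$ has more than $R$ sites. For given $x$ and $B$, the
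map $T\mapsto T\setminus B$ deletes whole components. It is injective, it
takes values in $\mc M$, and it lowers the energy by at least $h(|B|-1)$.
Since the rates are at most $1$,
\[
\mc D_U(f)\;\le\;|U|\,\mu_U(\mc M)\sum_{n\ge R}(e\Delta)^{n+1}e^{-\beta hn}
\;\le\;|U|\,\mu_U(\mc M)\,e\Delta\,e^{-\beta hR/2}\;.
\]
The lemma follows by comparing the two estimates.
\end{proof}

\begin{lemma}
\label{l2}
Assume that $0<h\le1/4$ and $W(G,4h)=\infty$. For every finite $F\subset
V$ and every $R$, there is an $(h,R)$-trap disjoint from $F$.
\end{lemma}

\begin{proof}
Suppose not. Then every finite nonempty $U\subset V\setminus F$ contains
a nonempty set $A$ with $|A|\le R$ and $\cut(A,U\setminus A)<2h|A|$.
Removing such sets one after the other, we partition $U$ into sets of
cardinality at most $R$, joined by at most $2h|U|$ edges.

Now let $U$ be any finite subset of $V$. If $2h|U|\ge\Delta|F|$,
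partition $U\setminus F$ as above and divide $U\cap F$ into singletons.
At most $4h|U|$ edges join distinct parts. If $2h|U|<\Delta|F|$, keep $U$
as a single part. In both cases the parts have bounded size. Thus
$W(G,4h)<\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt2}]
Choose $0<h\le1/4$ such that $W(G,4h)=\infty$. By Lemma \ref{l2}, there
are pairwise disjoint sets $U_1,U_2,\dots$ such that $U_R$ is an
$(h,R)$-trap. Let $J_{xy}=1$ if $x$ and $y$ belong to the same set $U_R$,
and $J_{xy}=0$ otherwise. By Lemma \ref{l1}, $\cls(U_R)\to\infty$ for
every $\beta$ satisfying \eqref{low}.
\end{proof}

It remains to prove the last statement of Corollary \ref{planar}. Let $U$
be the $n\times n$ grid, with $n$ even, and set $R=n^2/2$, $h=1/(2\sqrt
R)$. By the edge-isoperimetric inequality in the grid \cite{bl},
$\cut(A,U\setminus A)\ge\min\{2\sqrt{|A|},n\}\ge\sqrt{|A|}$ if $|A|\le
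R$. Hence $U$ is an $(h,R)$-trap, and Lemma \ref{l1} gives $\cls(U)\ge
e^{\beta/(8h)}/(4e)$. As $K=5$ and $\rho=h$, the exponent is of order
$\beta K^2/\rho$.

\end{document}
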